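\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\up}[1]{{}^{*}#1}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}[section]
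\newtheorem{lemma}[corollary]{Lemma}
\newtheorem{proposition}[corollary]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[corollary]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title[Return Probabilities on Polycyclic Groups]{Analysis of Return Probabilities and Confined Random Walks on Polycyclic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A symmetric random walk on a polycyclic group of exponential growth is back at its origin after an even number $n$ of steps with probability $\exp(-\Theta(n^{1/3}))$. We determine the constant in the exponent for every such group and every symmetric generating step distribution with finite second moment. It is given by an extremal problem for the Dirichlet eigenvalue of a polytope. The spectral distribution near zero and the spectral profile are obtained with the same precision. Two explicit cases are worked out, one of which shows that the constant depends on the commutator structure of the group.
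\end{abstract}
\maketitle

\section{Introduction}

The probability that a random walk on a group returns to its starting point is a basic link between probability and the geometry of the group. Kesten \cite{Kesten} showed that it decays subexponentially precisely for amenable groups. In the case of polynomial growth it decays like a power, see \cite{HSC}. Polycyclic groups, which include all lattices in simply connected solvable Lie groups, are the next class to consider. We will study the following quantities.

\begin{definition}[Return probability, spectral distribution and profile]
Let $\Gamma$ be a finitely generated group with identity $o$ and word length $|\cdot|$. As in \cite{BPS}, a probability measure $\mu$ on $\Gamma$ is \emph{admissible} if it is symmetric, its support generates $\Gamma$, and $\sum_g\mu(g)|g|^2<\infty$. Let $(S_n)_{n\ge0}$ be the right random walk with $S_0=o$ and step distribution $\mu$. The \emph{return probability} is $p_n:=\Prob(S_n=o)$.

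On $\ell^2(\Gamma)$, put $(\rho(g)f)(x):=f(xg)$, $M:=\sum_g\mu(g)\rho(g)$ and $\Delta:=I-M$. Let $\Pi_E$ be the spectral projection of $\Delta$ for the interval $[0,E]$. For a finite set $\Omega\subset\Gamma$, let $M_\Omega:=(\mu(x^{-1}y))_{x,y\in\Omega}$ be the transfer matrix of the walk confined to $\Omega$. The \emph{spectral distribution} and the \emph{spectral profile} are
\[
\cN(E):=\langle\Pi_E\delta_o,\delta_o\rangle,\qquad
\Lambda(v):=\inf_{1\le|\Omega|\le v}\big(1-\|M_\Omega\|\big).
\]
\end{definition}

Throughout the paper, $\Gamma$ is virtually polycyclic of exponential growth and $\mu$ is admissible. It is known that
\begin{equation}\label{eq:known}
\exp(-c_1n^{1/3})\le p_n\le\exp(-c_2n^{1/3})
\end{equation}
for even $n$ and some $c_1,c_2>0$. The upper bound is due to Varopoulos \cite{Varopoulos}, see also \cite{HSC}, and the lower bound to Alexopoulos \cite{Alexopoulos}. Other proofs and extensions to larger classes of groups were given by Coulhon, Grigor'yan and Pittet \cite{CGP}, by Pittet and Saloff-Coste \cite{PSC-rank}, and by Tessera \cite{Tessera}. Correspondingly, $\Lambda(v)=\Theta((\log v)^{-2})$, and Bendikov, Pittet and Sauer \cite{BPS} proved $-\log\cN(E)=\Theta(E^{-1/2})$ for all admissible measures.

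All these estimates lose a constant factor in the exponent. They leave open whether $n^{-1/3}\log p_n$ converges along the even integers, and what the limit is. Results of that precision are available for certain walks on wreath products, where the return probability reduces to a functional of the base walk and the theorem of Donsker and Varadhan \cite{DV} applies, see \cite{PSC-wreath}. For particular walks on lamplighter groups over $\Z$, Revelle \cite{Revelle} and Bartholdi and Woess \cite{BW} even found asymptotic equivalents of $p_n$. These groups are not polycyclic, and we do not know of a published determination of the constant in the polycyclic case.

The purpose of this paper is to settle the question for all virtually polycyclic groups. We prove that
\[
-\log p_n\sim3\Big(\frac\kappa2\Big)^{2/3}n^{1/3}\quad(n\text{ even}),\qquad
\kappa=\inf_hF(h)\sqrt{\lambda(h)}.
\]
Here $\lambda(h)$ is the first Dirichlet eigenvalue of a polytope $K_h$, and $F$ is a piecewise linear function that is read off from a nilpotent Lie algebra. The same number $\kappa$ governs $\cN$ and $\Lambda$. Lower order terms of $\log p_n$ are not determined.

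The plan of the proof has a parallel in lattice path enumeration. To count bidirectional ballot sequences, Hackl, Heuberger, Prodinger and Wagner \cite{HHPW} sort the paths by the strip $[0,h]$ they occupy, treat each strip through its transfer matrix, and then analyze the sum over $h$. On a polycyclic group the height is a vector, and the strips become polytopes. (Simplices play a similar role for the horocyclic products of trees studied in \cite{BNW}.) The main difficulty is to attach the right weight to a given height, since we have no formula for the probability that a path with prescribed heights closes up. We therefore decompose a vector of low energy according to height, in place of the set of paths.

Heights and the constant $\kappa$ are introduced in Section~\ref{sec:heights}. Section~\ref{sec:transfer} estimates the contribution of a single polytope (Proposition~\ref{prop:lower}). The decomposition by height is constructed in Section~\ref{sec:decomposition} (Proposition~\ref{prop:projections}). In Section~\ref{sec:main} we sum over the heights and arrive at the main result, Theorem~\ref{thm:main}. Explicit values are given in Corollaries~\ref{cor:cubic} and~\ref{cor:free}.

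\section{Heights and Polytopes}\label{sec:heights}

We start with three standard structural facts.

First, $\Gamma$ has a subgroup $\Gamma_0=NA$ of finite index, where $N$ is torsion-free, nilpotent and normal in $\Gamma_0$, and $A$ is nilpotent \cite[Chapter~3]{Segal}. Both $N$ and $A$ are finitely generated. We write $|\cdot|_A$ for a word length on $A$.

Second, $N$ is a cocompact lattice in a simply connected nilpotent Lie group $\exp\fn$, and conjugation induces an action $\Ad$ of $\Gamma_0$ on $\fn$. There is an additive lattice $\fn_\Z\subset\fn$, closed under brackets and invariant under $\Ad$, such that $\fn_\Z\subset\log N\subset q^{-1}\fn_\Z$ for some $q\in\N$ \cite[Chapter~6]{Segal}. We set $d:=\dim\fn$ and fix a Euclidean norm $|\cdot|$ on $\fn$.

Third, after replacing $A$ by a subgroup of finite index, the Zariski closure of $\Ad(A)$ is connected. It is then the direct product of a torus and a unipotent group \cite[10.6]{Borel}. Hence $\fn\otimes\C$ is a direct sum of subspaces on each of which $A$ acts by a character $\alpha$ times a unipotent representation. Only this decomposition is used, and for abelian $A$ it exists without passing to a subgroup.

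Grouping the summands according to the \emph{weight} $\chi=\log|\alpha|$ gives
\[
\fn=\fn_0\oplus\bigoplus_{\chi\in W}\fn_\chi,\qquad[\fn_\chi,\fn_{\chi'}]\subset\fn_{\chi+\chi'},
\]
where $W$ is the set of nonzero weights. We have
\begin{equation}\label{eq:Ad}
|\Ad(a)X|\le C(1+|a|_A)^d\,e^{\chi(a)}|X|\qquad\text{for }a\in A,\ X\in\fn_\chi.
\end{equation}
Here and below, $C$ and $c$ denote positive constants whose values may change. The weights vanish on $A\cap N$, so they extend to homomorphisms $\Gamma_0\to\R$ that vanish on $N$. Since $\det\Ad(a)=\pm1$, the dimensions $d_\chi:=\dim\fn_\chi$ satisfy $\sum_\chi d_\chi\chi=0$. The set $W$ is not empty. Otherwise all eigenvalues of the integer matrices $\Ad(a)$ would be roots of unity by Kronecker's theorem, and $\Gamma$ would be virtually nilpotent.

The \emph{height} of $\gamma\in\Gamma_0$ is $\varphi(\gamma):=(\chi(\gamma))_{\chi\in W}$. Let $V\subset\R^W$ be the linear span of all heights. We extend the height to $\Gamma$ harmonically, in the manner of Kotani and Sunada \cite{KS}. Let $T\ni o$ be a set of representatives of $\Gamma_0\backslash\Gamma$. Among all maps $\Phi\colon\Gamma\to V$ with $\Phi(o)=0$ and $\Phi(\gamma g)=\varphi(\gamma)+\Phi(g)$ for $\gamma\in\Gamma_0$, choose one that minimizes the trace of
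\begin{equation}\label{eq:Sigma}
\Sigma:=\frac1{|T|}\sum_{t\in T}\sum_{g\in\Gamma}\mu(g)\big(\Phi(tg)-\Phi(t)\big)\big(\Phi(tg)-\Phi(t)\big)^{\top}.
\end{equation}
If $\Gamma=\Gamma_0$, then $\Phi=\varphi$. This finite-dimensional quadratic problem decouples in any orthonormal basis of $V$, so $\Phi$ minimizes $\langle\Sigma y,y\rangle$ for every $y\in V$. Since the support of $\mu$ generates $\Gamma$, the matrix $\Sigma$ is positive definite on $V$.

The first order conditions say that $\Phi(S_n)$ is a martingale. The Markov chain $\Gamma_0S_n$ is finite and irreducible with uniform stationary distribution. By the martingale invariance principle, $\Phi(S_n)$ therefore scales to Brownian motion on $V$ with covariance $\Sigma$, whatever the initial coset.

Let $\cO:=(0,\infty)^W$ and $\one:=(1,\dots,1)$. Inequalities, maxima $h\vee h'$ and minima $h\wedge h'$ in $\R^W$ are understood coordinatewise. We always put $h_0:=0$ for the zero weight.

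\begin{definition}[The constant $\kappa$]\label{def:kappa}
For $h\in\cO$, let $K_h:=\{y\in V: y_\chi<h_\chi\text{ for all }\chi\in W\}$ and
\[
\lambda(h):=\inf\Big\{\frac12\int_V\langle\Sigma\nabla\psi,\nabla\psi\rangle:\ \psi\in C_c^\infty(K_h),\ \int_V\psi^2=1\Big\}.
\]
Fix a basis of each $\fn_\chi$, including $\fn_0$, and call its elements \emph{letters} of weight $\chi$. A \emph{monomial} is a formal iterated bracket of one or more letters. Its \emph{$h$-degree} is the sum of $h_\chi$ over the weights $\chi$ of its letters. Let $F(h)$ be the largest total $h$-degree of $d$ monomials whose values form a basis of $\fn$. Finally, set
\[
\kappa:=\inf_{h\in\cO}F(h)\sqrt{\lambda(h)}.
\]
\end{definition}

The letters themselves form a basis, so $F(h)\ge\sum_\chi d_\chi h_\chi$, with equality if $N$ is abelian. As $\sum_\chi d_\chi y_\chi=0$ on $V$, each coordinate $y_\chi$ ranges on $K_h$ over an interval of length at most $F(h)$. Thus $K_h$ is bounded and $\lambda(h)\ge\pi^2\Sigma_{\chi\chi}/(2F(h)^2)$. In particular, $0<\kappa<\infty$.

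For each $h\in\cO$, fix monomials $B_1,\dots,B_d$ attaining $F(h)$, and let $w_1,\dots,w_d\ge0$ be their $h$-degrees. For a scale $L\ge1$, define a norm on $\fn$ by
\[
\Big\|\sum_ix_iB_i\Big\|_{h,L}:=\max_i|x_i|e^{-Lw_i}.
\]
Its unit ball has volume proportional to $e^{LF(h)}$.

\begin{lemma}\label{lem:norm}
There is a constant $C$, depending on $h$ but not on $L$, such that $\|B\|_{h,L}\le Ce^{-Lw}$ for every monomial $B$ of $h$-degree $w$, and
\[
\|[X,Y]\|_{h,L}\le C\|X\|_{h,L}\|Y\|_{h,L}\qquad\text{for all }X,Y\in\fn.
\]
\end{lemma}

\begin{proof}
Only finitely many monomials are nonzero. If the expansion of $B$ involved some $B_i$ with $w_i<w$, then replacing $B_i$ by $B$ would give a basis of larger total degree. This proves the first estimate. The second follows by applying the first to $[B_i,B_j]$, which has degree $w_i+w_j$.
\end{proof}

\section{Transfer Matrices and Confined Random Walks}\label{sec:transfer}

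From now until the proof of Theorem~\ref{thm:main}, we assume that $\mu$ has finite support. A \emph{path} is a sequence $o=g_0,g_1,\dots,g_n$ with $\mu(g_{j-1}^{-1}g_j)>0$ for all $j$. It is \emph{$(h,L)$-confined} if $n\le L^4$ and $\Phi(g_j)\in LK_h$ for all $j$.

\begin{lemma}\label{lem:path}
The endpoint of every path can be written as $g_n=\exp(X)\,a\,t$ with $\exp X\in N$, $a\in A$, $t\in T$, $|a|_A\le Cn$ and $\varphi(a)=\Phi(g_n)+O(1)$, in such a way that the following holds. Whenever the path is $(h,L)$-confined, we have $\|X\|_{h,L}\le C_hL^{C}$, where $C_h$ depends on $h$ but not on $L$ or the path.
\end{lemma}

\begin{proof}
Write $g_j=\gamma_jt_j$ with $\gamma_j\in\Gamma_0$ and $t_j\in T$. The elements $\gamma_{j-1}^{-1}\gamma_j$ range over a fixed finite set. Hence $\gamma_{j-1}^{-1}\gamma_j=\exp(Y_j)a_j'$, where $Y_j\in\log N$ and $a_j'\in A$ also range over finite sets. With $a_j:=a_1'\cdots a_j'$, we find
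\[
\gamma_n=\exp(X_1)\cdots\exp(X_n)\,a_n,\qquad X_j:=\Ad(a_{j-1})Y_j,
\]
and $\varphi(a_j)=\Phi(g_j)-\Phi(t_j)$. This defines the factorization.

For a confined path, $\chi(a_j)\le Lh_\chi+O(1)$. By \eqref{eq:Ad} and Lemma~\ref{lem:norm}, applied to each weight component, $\|X_j\|_{h,L}$ is bounded by a polynomial in $L$. The Baker--Campbell--Hausdorff formula expresses $X$ as a linear combination, with bounded coefficients, of $O(n^d)$ brackets of at most $d$ of the $X_j$. Lemma~\ref{lem:norm} now gives the bound on $X$.
\end{proof}

This lemma limits the number of states a confined walk can reach, which yields one half of our result.

\begin{proposition}\label{prop:lower}
We have $\limsup_{v\to\infty}(\log v)^2\Lambda(v)\le\kappa^2$.
\end{proposition}

\begin{proof}
Fix $h\in\cO$ and $\varepsilon>0$. Let $\Omega$ be the set of endpoints of $(h,L)$-confined paths. Since $w_i\ge0$, a ball of radius $R\ge1$ for $\|\cdot\|_{h,L}$ contains $O(R^de^{LF(h)})$ points of $q^{-1}\fn_\Z$. The group $A$ has polynomial growth. Lemma~\ref{lem:path} thus shows that
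\begin{equation}\label{eq:size}
|\Omega|\le e^{L(F(h)+\varepsilon)}\qquad\text{for large }L.
\end{equation}

Let $B\subset K_h$ be a closed ball around $0$. By the eigenfunction expansion, there is a time $\tau$ such that Brownian motion with covariance $\Sigma$, started anywhere in $B$, stays in $K_h$ up to time $\tau$ and ends in the interior of $B$ with probability at least $2e^{-(\lambda(h)+\varepsilon)\tau}$. We apply the invariance principle and use the compactness of $B$. For large $L$, the walk started at any point with height in $LB$ keeps its height in $LK_h$ for $\lceil\tau L^2\rceil$ steps and ends with height in $LB$ with probability at least $e^{-(\lambda(h)+\varepsilon)\tau}$.

Concatenating such blocks, we obtain for $n=\lfloor L^4\rfloor$ that
\[
e^{-(\lambda(h)+\varepsilon)(n/L^2+\tau)}\le\Prob(S_0,\dots,S_n\in\Omega)=\sum_{x\in\Omega}M_\Omega^n(o,x)\le\|M_\Omega\|^n|\Omega|^{1/2}.
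\]
Therefore $1-\|M_\Omega\|\le(\lambda(h)+\varepsilon)L^{-2}+O(L^{-3})$. In view of \eqref{eq:size}, it remains to choose $L=(\log v)/(F(h)+\varepsilon)$, let $\varepsilon\to0$ after $v\to\infty$, and optimize over $h$.
\end{proof}

\begin{remark}
For simple random walk on $\Z$, the eigenvalues of the transfer matrix of the strip $[0,H]$ are the zeros of the Chebyshev polynomial $U_{H+1}$, cf.\ \cite[Section~2]{HHPW}. The largest is $\cos(\pi/(H+2))=1-\pi^2/(2H^2)+O(H^{-3})$. The quantity $1-\lambda(h)/L^2$ takes its place for the polytope $LK_h$.
\end{remark}

\section{Decomposition by Height}\label{sec:decomposition}

We have to show that no strategy is better than confinement. Throughout this section, we fix $b>0$ and assume that
\begin{equation}\label{eq:assumption}
\cN(L^{-2})\ge e^{-bL}
\end{equation}
along a sequence of scales $L\to\infty$. The aim, reached in Proposition~\ref{prop:upper}, is the inequality $b\ge\kappa$.

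Fix a free ultrafilter on this sequence and write $\lim_L$ for limits along it. Let $\up\Gamma$, $\up\fn$, and so on be the ultrapowers, whose elements are represented by sequences such as $g=(g_L)$. Let $\cH$ be the Hilbert space of bounded sequences in $\ell^2(\Gamma)$ with inner product $\lim_L\langle f_L,f_L'\rangle$, modulo sequences of norm zero. Acting termwise, $\rho$ defines a unitary representation of $\up\Gamma$ on $\cH$.

For $X\in\up\fn$, put $\ord X:=\lim_LL^{-1}\log|X_L|\in[-\infty,\infty]$. Valuations of this kind are familiar from asymptotic cones of solvable groups \cite{Cornulier}. For $h\in\cO$, define
\[
\fB_h:=\Big\{X\in\up\fn:\ \lim_L\frac{\log\|X_L\|_{h,L}}{L}<0\Big\},\qquad
\fL:=\bigcap_{m\ge1}m\cdot\up\fn_\Z,\qquad\fL_h:=\fL\cap\fB_h.
\]
These are nilpotent Lie algebras over $\Q$; for $\fB_h$ this follows from Lemma~\ref{lem:norm}. The algebra $\fL$ is invariant under $\Ad(\up\Gamma_0)$, and $\exp\fL_h$ is a subgroup of $\up N$. If $m_L$ denotes the largest factorial not exceeding $L$, then every sequence with $X_L\in m_L\fn_\Z$ lies in $\fL$.

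As a Lie algebra over $\Q$, the box $\fB_h$ is generated by the sets
\begin{equation}\label{eq:generators}
\{Y\in\up\fn_\chi:\ \ord Y<h_\chi\},\qquad\chi\in W\cup\{0\}.
\end{equation}
Indeed, these sets lie in $\fB_h$ by Lemma~\ref{lem:norm}. Conversely, a coefficient of $B_i$ of order less than $w_i$ can be split into factors, one for each letter of $B_i$, whose orders are less than the respective $h_\chi$. Consequently $\fB_h$ increases with $h$, and $\fB_{h\vee h'}$ is generated by $\fB_h$ and $\fB_{h'}$.

We need the same property for the lattice points. Let $\fr$ be the subalgebra of $\fn$ generated by the $\fn_\chi$ with $\chi\in W$. It is normalized by $\fn_0$, so it is an ideal. It need not be a rational subspace. Let $\fz:=\{Z\in\up\fn:\ord Z<0\}$. Then
\begin{equation}\label{eq:sandwich}
\Big\{Y\in\up\fr:\ \ord Y<\min_{\chi\in W}h_\chi\Big\}+\fz\ \subset\ \fB_h\ \subset\ \up\fr+\fz.
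\end{equation}
The first inclusion holds because $w_i\ge0$ and $\fr$ is spanned by monomials in letters of nonzero weight. The second holds because $\up\fr+\fz$ is a Lie algebra containing the sets \eqref{eq:generators}.

\begin{lemma}\label{lem:generation}
Let $h,h'\in\cO$.
\begin{enumerate}
\item If $h'\le h$, then $\fB_h=\fL_h+\fB_{h'}$.
\item The Lie algebra $\fL_{h\vee h'}$ is generated over $\Q$ by $\fL_h$ and $\fL_{h'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), we use the classical cut-and-project construction with a Pisot number, cf.\ \cite{Meyer}. Take coordinates with respect to a basis of $\fn_\Z$. Since $\Ad(A)$ consists of integer matrices, the spaces $\fn_\chi$ are defined over a real number field $k$. Hence $\fr$ has a basis $(R_i)$ with coordinates in the ring of integers $\mathfrak o_k$. Choose $\theta\in\mathfrak o_k$ with $\theta>1$, and $\vartheta\in(0,1)$, such that $|\sigma\theta|\le\vartheta$ for all embeddings $\sigma\ne\mathrm{id}$ of $k$ into $\C$.

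The ring $\mathfrak o_k$ is a lattice in $k\otimes\R$. For every $x\in\R$ and $j\in\N_0$, we can therefore approximate $(\theta^{-j}x,0,\dots,0)$ by a lattice point with bounded error. Multiplying by $\theta^j$ gives $z\in\mathfrak o_k$ with
\[
|z-x|\le C\theta^j\qquad\text{and}\qquad|\sigma z|\le C\vartheta^j\quad\text{for }\sigma\ne\mathrm{id}.
\]
Let $Y\in\up\fr$ and write $Y_L=m_L\sum_ix_iR_i$. Approximate each $x_i$ by some $z_i$ as above, with $j=\lfloor\eta L\rfloor$ for a small $\eta>0$. Then
\[
X_L:=m_L\sum_i\sum_\sigma\sigma(z_iR_i)
\]
lies in $m_L\fn_\Z$, so $X\in\fL$. The term $\sigma=\mathrm{id}$ differs from $Y$ by an element of $\up\fr$ of order at most $\eta\log\theta$. The other terms lie in $\fz$. For small $\eta$, \eqref{eq:sandwich} gives $X-Y\in\fB_{h'}$. Hence $\fB_h\subset\up\fr+\fz\subset\fL+\fB_{h'}$. Since $\fB_{h'}\subset\fB_h$, this proves (1).

For (2), let $\fm$ be the Lie algebra generated by $\fL_h$ and $\fL_{h'}$. We show by induction on $r$ that every bracket of $r$ elements of $\fB_h\cup\fB_{h'}$ lies in $\fm+\fB_{h\wedge h'}$. By (1), each entry is the sum of an element of $\fL_h\cup\fL_{h'}$ and an element of $\fB_{h\wedge h'}$. This settles the case $r=1$.

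For $r\ge2$, expand the bracket accordingly. One term lies in $\fm$, and each other term has an entry $Z\in\fB_{h\wedge h'}$. By the Jacobi identity, such a term is a linear combination of brackets in which $Z$ is first bracketed with a single other entry $Y$. As $[Z,Y]\in\fB_h\cup\fB_{h'}$, the induction hypothesis applies.

Thus $\fB_{h\vee h'}\subset\fm+\fB_{h\wedge h'}$. Intersecting with $\fL\supset\fm$, we get $\fL_{h\vee h'}\subset\fm+\fL_{h\wedge h'}=\fm$. The reverse inclusion is clear.
\end{proof}

The next lemma replaces Fourier analysis on $N$. For connected subgroups of nilpotent Lie groups it appears in work of Austin \cite[Corollary~5.3]{Austin}, and related bounds on angles between fixed subspaces are given in \cite{EJ,CK}. Our representation has no continuity properties, so we include a proof.

\begin{lemma}\label{lem:commute}
Let $\mathfrak g$ be a nilpotent Lie algebra over $\Q$ and $\rho$ a unitary representation of the abstract group $\exp\mathfrak g$. For $\cX\subset\mathfrak g$, let $P_\cX$ be the orthogonal projection onto the vectors fixed by $\exp(\Q X)$ for all $X\in\cX$. Then $P_\cX$ depends only on the Lie algebra generated by $\cX$, and $P_\cX P_\cY=P_{\cX\cup\cY}$.
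\end{lemma}

\begin{proof}
If $\cX$ generates $\fm$, then the groups $\exp(\Q X)$ with $X\in\cX$ generate $\exp\fm$ modulo its commutator subgroup $\exp[\fm,\fm]$. By nilpotency, they generate $\exp\fm$. This is the first assertion.

For the second, it suffices to prove that $P_X$ and $P_Y$ commute for single elements $X$ and $Y$. We use induction on the nilpotency class $r$ of the algebra $\fm$ they generate. The abelian case is clear. For $r\ge2$, the elements $Y_j:=e^{j\ad X}Y$, $j\in\Z$, lie in the algebra $\Q Y+[\fm,\fm]$, whose class is less than $r$. Hence the projections $P_{Y_j}$ commute.

By the Vandermonde determinant, any $r$ of the $Y_j$ with distinct indices span the space $\cY:=\operatorname{span}_\Q\{(\ad X)^iY:0\le i<r\}$. It follows that the $R_j:=P_{Y_j}-P_\cY$ are commuting projections, any $r$ of which have product zero. Therefore $R_1+\dots+R_m\le rI$ for every $m$.

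The space $\cY$ is invariant under $\ad X$. So $P_\cY$ commutes with $\rho(\exp\Q X)$ and with $P_X$, and $R_j=\rho(\exp jX)R_0\rho(\exp jX)^{-1}$. This yields
\[
mP_XR_0P_X=P_X(R_1+\dots+R_m)P_X\le rI
\]
for all $m$, whence $R_0P_X=0$. Thus $P_YP_X=P_\cY P_X$ is self-adjoint, which means that $P_X$ and $P_Y$ commute.
\end{proof}

We also use the exponential distortion of $\fr$, which goes back to Guivarc'h \cite{Guivarch} and Osin \cite{Osin}.

\begin{lemma}\label{lem:distortion}
There is a constant $C$ such that $\lim_L|\exp X_L|/L\le C\eta$ for all $\eta>0$ and all $X\in\fL_{\eta\one}$, where the word length is taken in $\Gamma$.
\end{lemma}

\begin{proof}
Choose $a\in A$ with $\chi(a)\ne0$ for all $\chi\in W$. Let $G:=\exp\fn\rtimes\Z$, where the generator of $\Z$ acts by $\Ad(a)$, and let $|\cdot|_G$ be the word length for a compact generating set. The group $N\rtimes\Z$ is a cocompact lattice in $G$ and maps homomorphically to $\Gamma$. Hence $|g|\le C(1+|g|_G)$ for $g\in N$.

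We claim that $|\exp Y|_G\le C\log(2+|Y|)$ for $Y\in\fr$. For $Y\in\fn_\chi$ with $\chi\in W$, this follows from \eqref{eq:Ad} by conjugation with a power of $a$. In general, we use descending induction along the lower central series $(\fr^i)$. Modulo $\fr^{i+1}$, an element $Y\in\fr^i$ is a sum of boundedly many brackets of $i$ such weight vectors, each of norm $O(1+|Y|)$. The product of the corresponding group commutators equals $\exp(Y)\exp(Y')$, where $Y'\in\fr^{i+1}$ is polynomially bounded in $|Y|$. The claim follows.

Now let $X\in\fL_{\eta\one}$, so that $\ord X\le d\eta$. By \eqref{eq:sandwich} and the Baker--Campbell--Hausdorff formula, $\exp X=\exp Y\exp Z$ with $Z\in\fz$, $Y\in\up\fr$ and $\ord Y\le d^2\eta$. The claim applies to $Y$, and $\exp Z$ has bounded length in $G$.
\end{proof}

Let $P_h:=P_{\fL_h}$ be the projection of $\cH$ onto the vectors fixed by $\exp\fL_h$. It plays the role of the event that the available height is at least $h$. We will apply it to the unit vector $f=(f_L)\in\cH$ given by
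\[
f_L:=\cN(L^{-2})^{-1/2}\,\Pi_{L^{-2}}\delta_o.
\]
By the spectral theorem,
\begin{equation}\label{eq:energy}
\E\|\rho(S_n)f_L-f_L\|^2=2\langle(I-M^n)f_L,f_L\rangle\le\frac{2n}{L^2}.
\end{equation}
The case $n=1$ and the triangle inequality give
\begin{equation}\label{eq:lipschitz}
\|\rho(g)f_L-f_L\|\le C|g|/L\qquad\text{for all }g\in\Gamma.
\end{equation}

\begin{proposition}\label{prop:projections}
The projections $P_h$, $h\in\cO$, have the following properties.
\begin{enumerate}
\item $P_hP_{h'}=P_{h\vee h'}$.
\item $\|f-P_{\eta\one}f\|\le C\eta$ for all $\eta>0$.
\item $P_hf=0$ if $F(h)>b$.
\item Let $\varepsilon>0$, let $g_L$ be the endpoint of a $(\frac\varepsilon2\one,L)$-confined path for each $L$, and put $y:=\lim_L\Phi(g_L)/L$. Then there is $\gamma\in\up\Gamma_0$ with $\rho(\gamma)f=\rho(g)f$ and
\[
\rho(\gamma)^{-1}P_h\rho(\gamma)=P_{h-y}\qquad\text{for all }h\ge\varepsilon\one.
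\]
\end{enumerate}
\end{proposition}

\begin{proof}
Property (1) combines Lemma~\ref{lem:generation} and Lemma~\ref{lem:commute}. For (2), recall that $P_{\eta\one}f$ is the point of least norm in the closed convex hull of the orbit of $f$ under $\exp\fL_{\eta\one}$. By Lemma~\ref{lem:distortion} and \eqref{eq:lipschitz}, this orbit stays within distance $C\eta$ of $f$.

We turn to (3). The operator $\Pi_{L^{-2}}$ is a real projection commuting with left translations. Hence $\psi:=\Pi_{L^{-2}}\delta_o$ satisfies $\langle\rho(g)\psi,\psi\rangle=\psi(g)$ and $\|\psi\|^2=\cN(L^{-2})$. Together with \eqref{eq:assumption}, this shows that
\[
\sum_{g\in\Gamma}|\langle\rho(g)f_L,f_L\rangle|^2=\frac1{\cN(L^{-2})}\le e^{bL}.
\]
For a finite set $\Omega\subset\Gamma$, the Cauchy--Schwarz inequality then gives
\begin{equation}\label{eq:average}
\Big\|\frac1{|\Omega|}\sum_{g\in\Omega}\rho(g)f_L\Big\|^2
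=\frac1{|\Omega|^2}\sum_{g,g'\in\Omega}\langle\rho(g'^{-1}g)f_L,f_L\rangle
\le\Big(\frac{e^{bL}}{|\Omega|}\Big)^{1/2}.
\end{equation}
Choose $\eta>0$ with $F(h)-d\eta>b$, and set
\[
\Omega_L:=\{\exp X:\ X\in m_L\fn_\Z,\ \|X\|_{h,L}\le e^{-\eta L}\}.
\]
By Blichfeldt's pigeonhole argument, the number of lattice points in a symmetric convex body is at least $2^{-d}$ times the ratio of its volume to the covolume of the lattice. So $|\Omega_L|\ge cL^{-d}e^{L(F(h)-d\eta)}$, and the right-hand side of \eqref{eq:average} tends to zero for $\Omega=\Omega_L$.

Every sequence with terms in $\Omega_L$ lies in $\exp\fL_h$ and therefore fixes $f':=P_hf$. Selecting a maximizing element for each $L$, we see that $\lim_L\max_{g\in\Omega_L}\|\rho(g)f_L'-f_L'\|=0$. Consequently
\[
\|f'\|^2=\langle f,f'\rangle=\lim_L\Big\langle\frac1{|\Omega_L|}\sum_{g\in\Omega_L}\rho(g)f_L,\ f_L'\Big\rangle=0.
\]

For (4), write $g=\exp(X)\,a\,t$ by applying Lemma~\ref{lem:path} termwise, and put $\gamma:=\exp(X)a$. By \eqref{eq:lipschitz} we have $\rho(t)f=f$, so $\rho(g)f=\rho(\gamma)f$. Let $h\ge\varepsilon\one$; note that $h-y\in\cO$. The paths are $(h,L)$-confined, so $\|X_L\|_{h,L}$ grows at most polynomially. By Lemma~\ref{lem:norm}, the maps $e^{\pm\ad X}$ preserve $\fB_h$.

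By \eqref{eq:Ad}, applied to $a$ and $a^{-1}$, the automorphism $\Ad(a)^{-1}$ lowers the order on $\up\fn_\chi$ by exactly $y_\chi$, and preserves it on $\up\fn_0$. It thus maps the generators \eqref{eq:generators} of $\fB_h$ onto those of $\fB_{h-y}$. Since $\Ad(\gamma)$ preserves $\fL$, we conclude that $\Ad(\gamma)^{-1}\fL_h=\fL_{h-y}$. This proves (4).
\end{proof}

\section{Return Probabilities on Polycyclic Groups}\label{sec:main}

We can now split $f$ according to its height. The norms of the pieces form a scalar function, to which the definition of $\lambda(h)$ applies.

\begin{proposition}\label{prop:upper}
We have $\limsup_{E\to0}\sqrt E\,\log\cN(E)\le-\kappa$.
\end{proposition}

\begin{proof}
We assume \eqref{eq:assumption} and have to show that $b\ge\kappa$. Fix $0<\varepsilon<1/4$. The constants below do not depend on $\varepsilon$. Let $\mathbf e_\chi$ be the unit vectors of $\R^W$, and write $m(h):=\min_{\chi\in W}h_\chi$.

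\emph{Summation over the heights.} For $h\in\cO$, define the projection
\[
Q_h:=\prod_{\chi\in W}(P_h-P_{h+\varepsilon\mathbf e_\chi}).
\]
For $j\in\N_0^W$, Proposition~\ref{prop:projections}(1) gives
\[
Q_{h+\varepsilon j}=\prod_{\chi\in W}\big(P_{h+\varepsilon j_\chi\mathbf e_\chi}-P_{h+\varepsilon(j_\chi+1)\mathbf e_\chi}\big).
\]
Hence these projections are mutually orthogonal, and their sum telescopes. Since $F(h)\ge\max_\chi h_\chi$, Proposition~\ref{prop:projections}(3) yields
\begin{equation}\label{eq:height-sum}
\sum_{j\in\N_0^W}Q_{h+\varepsilon j}f=P_hf.
\end{equation}
For every $f'\in\cH$, the function $h\mapsto\|Q_hf'\|^2$ is a signed sum of coordinatewise monotone functions, so it is Lebesgue measurable. By orthogonality,
\begin{equation}\label{eq:bessel}
\varepsilon^{-|W|}\int_\cO\|Q_hf'\|^2\,dh\le\|f'\|^2.
\end{equation}

Put $u(h):=\varepsilon^{-|W|/2}\|Q_hf\|$ on $\cO$, and $u:=0$ elsewhere in $\R^W$. Then $\int u^2\le1$, and $u(h)\ne0$ implies $F(h)\le b$. For $\eta>0$, equation \eqref{eq:height-sum} and Proposition~\ref{prop:projections}(2) give
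\begin{equation}\label{eq:mass}
\int_{m(h)\ge\eta}u^2=\varepsilon^{-|W|}\int_{\eta\one+[0,\varepsilon)^W}\|P_hf\|^2\,dh
\ge\|P_{(\eta+\varepsilon)\one}f\|^2\ge1-C(\eta+\varepsilon)^2.
\end{equation}

\emph{The energy of $u$.} For $y\in V$, let
\[
J(y):=\int_{m(h)\ge\varepsilon}|u(h)-u(h-y)|^2\,dh.
\]
This function is continuous and bounded by $4$. Let $g$ and $y$ be as in Proposition~\ref{prop:projections}(4). Then $\|Q_{h-y}f\|=\|Q_h\rho(g)f\|$ for $h\ge\varepsilon\one$. The triangle inequality and \eqref{eq:bessel} imply
\begin{equation}\label{eq:J}
J(y)\le\|\rho(g)f-f\|^2.
\end{equation}
Let $r_L$ be the maximum of $J(\Phi(g)/L)-\|\rho(g)f_L-f_L\|^2$ over the endpoints $g$ of all $(\frac\varepsilon2\one,L)$-confined paths. The trivial path shows that $r_L\ge0$. Applying \eqref{eq:J} to a sequence of maximizers gives $\lim_Lr_L=0$.

Now fix $0<t<1$ and put $n=\lfloor tL^2\rfloor$. By Azuma's maximal inequality, the path $S_0,\dots,S_n$ fails to be $(\frac\varepsilon2\one,L)$-confined with probability at most $Ce^{-c\varepsilon^2/t}$. Using \eqref{eq:energy}, we obtain
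\[
\E J(\Phi(S_n)/L)\le2t+r_L+Ce^{-c\varepsilon^2/t}.
\]
Let $\xi$ be a centered Gaussian vector in $V$ with covariance $\Sigma$. Passing to the limit in $L$, the central limit theorem gives
\begin{equation}\label{eq:u-energy}
\E J(\sqrt t\,\xi)\le2t+Ce^{-c\varepsilon^2/t}.
\end{equation}

\emph{Removing the boundary layer.} Define a Lipschitz function $\zeta$ on $\R^W$ by $\zeta(h)=0$ for $m(h)\le\varepsilon$, by $\zeta(h)=1$ for $m(h)\ge\sqrt\varepsilon$, and by
\[
\zeta(h)=\frac{2\log(m(h)/\varepsilon)}{\log(1/\varepsilon)}
\]
in between. The transition region is covered by $O(\log(1/\varepsilon))$ layers $\eta\le m(h)<2\eta$ with $\eta\ge\varepsilon$. On such a layer, $|\nabla\zeta|\le2/(\eta\log(1/\varepsilon))$ almost everywhere, and the integral of $u^2$ is $O(\eta^2)$ by \eqref{eq:mass}. With $U:=\zeta u$, we therefore have
\begin{equation}\label{eq:cutoff}
\int|\nabla\zeta|^2u^2\le\frac C{\log(1/\varepsilon)},\qquad\int U^2\ge1-C\varepsilon.
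\end{equation}
In $L^2(\R^W)$, the triangle inequality gives
\[
\|U-U(\cdot-y)\|\le J(y)^{1/2}+\|(\zeta(\cdot+y)-\zeta)u\|.
\]
We substitute $y=\sqrt t\,\xi$. The first term is controlled by \eqref{eq:u-energy}, and the second by dominated convergence and \eqref{eq:cutoff}. By Minkowski's inequality,
\begin{equation}\label{eq:U-upper}
\limsup_{t\to0}\frac{\E\|U-U(\cdot-\sqrt t\,\xi)\|^2}{2t}\le\Big(1+\frac C{\sqrt{\log(1/\varepsilon)}}\Big)^2.
\end{equation}

\emph{The Dirichlet eigenvalue.} The restriction of $U$ to almost every translate of $V$ is square integrable. Consider such a translate on which $U$ does not vanish identically, and choose a point $h$ in it with $U(h)\ne0$. Then $h\in\cO$ and $F(h)\le b$, so $\lambda(h)\ge\kappa^2/b^2$.

The function $\psi(y):=U(h-y)$ on $V$ vanishes unless $y\le h-\varepsilon\one$. Thus it has compact support in $K_h$. By Plancherel's theorem and monotone convergence,
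\[
\frac{\E\|\psi-\psi(\cdot+\sqrt t\,\xi)\|^2}{2t}
=\int_V\frac{1-e^{-t\langle\Sigma p,p\rangle/2}}t\,|\hat\psi(p)|^2\,dp
\ \longrightarrow\ \frac12\int_V\langle\Sigma p,p\rangle|\hat\psi(p)|^2\,dp
\]
as $t\to0$. If the limit is finite, then $\psi\in H_0^1(K_h)$. In either case, the limit is at least $\lambda(h)\|\psi\|^2$.

We integrate over the translates of $V$ and use Fatou's lemma. Together with \eqref{eq:cutoff} and \eqref{eq:U-upper}, this gives
\[
\frac{\kappa^2}{b^2}(1-C\varepsilon)\le\Big(1+\frac C{\sqrt{\log(1/\varepsilon)}}\Big)^2.
\]
Letting $\varepsilon\to0$ proves that $b\ge\kappa$.
\end{proof}

Propositions~\ref{prop:lower} and~\ref{prop:upper} involve the same constant, and an elementary inequality turns each into the converse of the other.

\begin{theorem}[Asymptotics of random walks on polycyclic groups]\label{thm:main}
Let $\Gamma$ be a virtually polycyclic group of exponential growth. Let $\mu$ be a symmetric probability measure on $\Gamma$ with generating support and finite second moment, and let $\kappa\in(0,\infty)$ be given by Definition~\ref{def:kappa}. Then the return probability satisfies
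\begin{equation}\label{eq:main-p}
p_n=\exp\Big(-\big(3(\kappa/2)^{2/3}+o(1)\big)\,n^{1/3}\Big)
\end{equation}
as $n\to\infty$ through the even integers. The spectral distribution and the spectral profile satisfy
\begin{equation}\label{eq:main-N}
-\log\cN(E)\sim\frac\kappa{\sqrt E}\quad(E\to0),\qquad
\Lambda(v)\sim\frac{\kappa^2}{(\log v)^2}\quad(v\to\infty).
\end{equation}
\end{theorem}

\begin{remark}
In particular, $\kappa$ depends only on $\Gamma$ and $\mu$, and not on the choices made in Section~\ref{sec:heights}. The measure enters only through the covariance $\Sigma$.
\end{remark}

\begin{proof}
By the Perron--Frobenius theorem, $\Lambda(v)$ is the infimum of $\langle\Delta\psi,\psi\rangle$ over unit vectors $\psi$ supported on at most $v$ points. Such a vector satisfies $\|\Pi_E\psi\|^2\le\cN(E)\|\psi\|_1^2\le v\cN(E)$. Hence
\begin{equation}\label{eq:duality}
\Lambda(v)\ge E\big(1-v\cN(E)\big).
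\end{equation}

Suppose first that $\mu$ has finite support. For $0<b<\kappa$ and $E=b^2/(\log v)^2$, Proposition~\ref{prop:upper} gives $v\cN(E)\to0$. Thus \eqref{eq:duality} shows that $\liminf(\log v)^2\Lambda(v)\ge b^2$. For $b>\kappa$ and $v=\exp(b/\sqrt E)$, Proposition~\ref{prop:lower} and \eqref{eq:duality} give $v\cN(E)\ge1-\kappa^2/b^2-o(1)$. Together with the two propositions, these bounds prove \eqref{eq:main-N}.

For general $\mu$, let $\mu_R$ be obtained by moving the mass outside the ball of radius $R$ to $o$. We mark the associated objects by the index $R$. Take the word length with respect to a finite symmetric generating set contained in the support of $\mu$. Every subadditive function $\ell\colon\Gamma\to[0,\infty)$ with $\ell(o)=0$ satisfies $\ell(g)\le|g|\max_{|s|=1}\ell(s)$, and so
\[
\sum_{|g|>R}\mu(g)\ell(g)^2\le\varepsilon_R\sum_{|g|\le R}\mu(g)\ell(g)^2,\qquad
\varepsilon_R:=C\sum_{|g|>R}\mu(g)|g|^2\to0.
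\]
We apply this to $\ell(g)=\|\rho(g)\psi-\psi\|$, and to $\ell(g)=(\sum_{t\in T}\langle y,\Phi(tg)-\Phi(t)\rangle^2)^{1/2}$ for every competitor $\Phi$ in \eqref{eq:Sigma}. The result is
\[
\Delta_R\le\Delta\le(1+\varepsilon_R)\Delta_R,\qquad\Sigma_R\le\Sigma\le(1+\varepsilon_R)\Sigma_R.
\]
It follows that $\kappa_R\to\kappa$ and $\Lambda_R\le\Lambda\le(1+\varepsilon_R)\Lambda_R$. The min--max principle for the von Neumann dimension \cite[Chapter~2]{Lueck} states that a larger operator has a smaller spectral distribution. Hence $\cN_R(E/(1+\varepsilon_R))\le\cN(E)\le\cN_R(E)$. Letting $R\to\infty$ extends \eqref{eq:main-N} to $\mu$.

Finally, $p_n=\int_{[0,2]}(1-E)^n\,d\cN(E)$. The interval $[0,1]$ contributes
\[
I_n:=n\int_0^1(1-E)^{n-1}\cN(E)\,dE.
\]
By \eqref{eq:main-N} and Laplace's method,
\[
-\log I_n\sim\min_{E>0}\Big(nE+\frac\kappa{\sqrt E}\Big)=3\Big(\frac\kappa2\Big)^{2/3}n^{1/3}.
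\]
For even $n$, the contribution of $(1,2]$ is nonnegative and at most
\[
\int_{(1,2]}(E-1)^{n-1}\,d\cN(E)=I_{n-1}-p_{n-1}\le I_{n-1}.
\]
Thus $I_n\le p_n\le I_n+I_{n-1}$, which proves \eqref{eq:main-p}.
\end{proof}

We close with two cases in which the extremal problem can be solved explicitly. In the first, the confining polytopes are triangles.

\begin{corollary}[A group of the form $\Z^3\rtimes\Z^2$]\label{cor:cubic}
Let $\theta_j=2\cos(2\pi j/7)$ for $j=1,2,3$, and let $\Gamma=\Z[\theta_1]\rtimes\langle\theta_1,\theta_2,\theta_3\rangle$, where the units act by multiplication. Let $\mu$ be uniform on the two translations by $\pm1$ and the six units $\theta_j^{\pm1}$. With $s^2:=\sum_j(\log|\theta_j|)^2$, we have
\[
-\log p_n\sim\frac32(\pi s)^{2/3}n^{1/3}\qquad(n\text{ even}),
\]
where $\frac32(\pi s)^{2/3}\approx3.271$.
\end{corollary}

\begin{proof}
The three weights are the logarithms of the absolute values of the real embeddings. So $V=\{y_1+y_2+y_3=0\}$ and $F(h)=h_1+h_2+h_3$. The heights of the $\theta_j$ are cyclic shifts of each other, which gives $\Sigma=\frac38s^2I$ on $V$. The polytope $K_h$ is an equilateral triangle with side $\sqrt2F(h)$. By Lam\'e's formula, the first Dirichlet eigenvalue of the Laplacian on an equilateral triangle with side $\ell$ is $16\pi^2/(3\ell^2)$. Hence $\lambda(h)=\pi^2s^2/(2F(h)^2)$ and $\kappa=\pi s/\sqrt2$.
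\end{proof}

The second case exhibits the contribution of the brackets to $F$.

\begin{corollary}[Extensions of free nilpotent groups]\label{cor:free}
Let $N$ be a free nilpotent group on two generators, and let $D$ be its degree of growth. Let $\Gamma=N\rtimes\Z$, where the generator of $\Z$ acts on $N/[N,N]=\Z^2$ with eigenvalues $e^{\pm\alpha}$, $\alpha>0$. If $\mu$ is admissible and its projection to $\Z$ has variance $\sigma^2$, then
\[
-\log p_n\sim\frac32\Big(\frac{\pi\sigma\alpha D}2\Big)^{2/3}n^{1/3}\qquad(n\text{ even}).
\]
\end{corollary}

\begin{proof}
Let $\chi$ be the weight with value $\alpha$ on the generator of $\Z$. The algebra $\fn$ is free nilpotent on some $X\in\fn_\chi$ and $Y\in\fn_{-\chi}$, and we choose brackets of $X$ and $Y$ as letters. By the Bass--Guivarc'h formula and symmetry, every basis consisting of such brackets contains each of $X$ and $Y$ exactly $D/2$ times in total.

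Parametrize $V$ by the $\Z$-coordinate. Then $K_h$ is an interval $(-\ell_1,\ell_2)$, and $\lambda(h)=\pi^2\sigma^2/(2(\ell_1+\ell_2)^2)$. As $h_\chi\ge\alpha\ell_2$ and $h_{-\chi}\ge\alpha\ell_1$, we have $F(h)\ge\alpha(\ell_1+\ell_2)D/2$. Equality holds for $h_{j\chi}=j\alpha\ell_2$ and $h_{-j\chi}=j\alpha\ell_1$, $j\ge1$, because rewriting a letter in terms of $X$ and $Y$ then never decreases its degree. Therefore $\kappa=\pi\sigma\alpha D/(2\sqrt2)$.
\end{proof}

For the Heisenberg group we have $D=4$. If it is replaced by $\Z^3$, with the same eigenvalues $e^{\alpha},e^{-\alpha},1$ and the same $\sigma$, then $\kappa$ is halved and the constant in \eqref{eq:main-p} is divided by $2^{2/3}$. The weights and the covariance alone thus do not determine the rate of decay.

\end{document}
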